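\documentclass[12pt]{amsart}
\usepackage[vmargin=2.6cm,hmargin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[3]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Sexp}{\mathcal{S}^{\exp}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\nn}{\nonumber}

\title[Sharp comparison theorems for quadratic BSDEs]{Sharp comparison theorems for quadratic BSDEs with unbounded terminal values and applications to stochastic Riccati equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

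\begin{abstract}
In this paper, we decide whether a quadratic backward stochastic differential equation with a nonconvex generator has at most one solution with exponential moments of all orders. The answer is negative, already for the generators $z|z|$ and $z_1^2-z_2^2$, and the right integrability is doubly exponential. We first prove a comparison theorem for diagonally quadratic systems with jumps in the class $\E\exp(e^{\lambda\sup|Y|})<\infty$, for $\lambda$ above an explicit threshold. We then construct scalar equations with a continuum of solutions for every $\lambda$ below it. The threshold is $3\gamma$ for the class of generators whose gradient grows at most like $\gamma|z|$, and we also compute it for each individual generator $f(z)$ with Lipschitz gradient. Finally, we find the critical exponent for unique solvability of a cone-constrained stochastic Riccati equation with an unbounded terminal weight.
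\end{abstract}

\maketitle

\subsection*{Keywords:} Quadratic backward stochastic differential equations, unbounded terminal value, nonconvex generator, comparison theorem, non-uniqueness, stochastic Riccati equation.
\subsection*{Mathematics Subject Classification (2020):} 60H10. 60H30. 60J76. 93E20.

\section{Introduction}

Pardoux and Peng \cite{PP} proved that the backward stochastic differential equation (BSDE)
\begin{align}\label{bsde}
Y_t=\xi+\int_t^T f(s,Y_s,Z_s)\dd s-\int_t^T Z_s^{\top}\dd W_s,\quad t\in[0,T],
\end{align}
is well posed when the generator $f$ is Lipschitz. The generators met in stochastic control, differential games and finance are often quadratic in $z$ instead, and typically satisfy
\begin{align}\label{loclip}
|f(t,y,z)-f(t,y,\ov z)|\leq \Big(L+\frac{\gamma}{2}\big(|z|+|\ov z|\big)\Big)|z-\ov z|.
\end{align}
For bounded $\xi$, scalar quadratic BSDEs were solved by Kobylanski \cite{Ko}. In that case $\int Z^\top\mathrm{d}W$ is a BMO martingale, and \eqref{loclip} yields uniqueness through the Girsanov theorem; see Hu, Imkeller and M\"uller \cite{HIM}. Hu and Tang \cite{HT} extended the bounded theory to diagonally quadratic systems.

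For unbounded $\xi$, Briand and Hu \cite{BH06} obtained existence under an exponential moment condition. They then proved in \cite{BH08} that the solution is unique among those with exponential moments of all orders, provided that $f$ is convex or concave in $z$. Delbaen, Hu and Richou \cite{DHR11,DHR15} lowered the order of the required moment for convex generators. Fan, Hu and Tang \cite{FHT23} treated unbounded solutions of systems whose components are convex or concave.

Convexity is needed neither for existence nor for uniqueness of bounded solutions, so it is natural to ask whether \eqref{loclip} can replace it in \cite{BH08}. Richou \cite{Ri} and Briand and Richou \cite{BR} obtained positive results when $\xi$ is a sufficiently regular functional of a forward diffusion. Fan, Hu and Tang \cite{FHT20} covered strictly quadratic generators with an extended convexity property. Examples of non-uniqueness are known for convex quadratic generators \cite{AIP,FMW}, where the extra solutions necessarily lack some exponential moments, and for superquadratic generators \cite{DHB}. To the best of our knowledge, the question itself has remained open, and no integrability condition on $\xi$ short of boundedness was known to give uniqueness under \eqref{loclip} alone. We refer to \cite{FHTguide} for a survey of the scalar theory.

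This paper answers the question and identifies the integrability that uniqueness requires. Exponential moments of all orders are not enough. The relevant condition is
\begin{align}\label{double}
\E\big[\exp\big(e^{\lambda|\xi|}\big)\big]<\infty .
\end{align}
Suppose that $f$ satisfies \eqref{loclip}, is Lipschitz in $y$, and is bounded at $z=0$. If \eqref{double} holds with $\lambda>3\gamma$, then \eqref{bsde} has exactly one solution with exponential moments of all orders. In the other direction, there is a smooth deterministic generator $f(z)$ satisfying \eqref{loclip} with the following property: for every $\lambda<3\gamma$, some $\xi$ satisfying \eqref{double} admits a continuum of such solutions. For an individual generator $f(z)$ with Lipschitz gradient, the threshold is
\[
\frac{4\kappa_+\kappa_-}{\kappa_++\kappa_-},\qquad\text{where}\quad
\kappa_\pm=\limsup_{|z|\to\infty}\frac{\big(z^\top\nabla f(z)-f(z)\big)^{\pm}}{|z|^2}.
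\]
If this generator is also homogeneous of degree two, then the uniqueness theorem of \cite{BH08} holds for it if and only if it does not change sign. We do not decide the case in which $\lambda$ equals the threshold.

Our main tool is a comparison theorem built on the idea of Hu, Shi and Xu \cite{HSX}. To compare multi-dimensional BSDEs with jumps (BSDEJs), they dispense with the Girsanov theorem and apply It\^o's formula to the squared positive part of the difference of two solutions. An elementary inequality absorbs the jumps, and the coupling is expressed through the values of the solutions just after a jump. For the related viability approach to Lipschitz systems, see Hu and Peng \cite{HP} and Zhu \cite{Zhu}. A method free of measure changes suits our problem, because the candidate Girsanov density can be a strict local martingale. We replace the square by a weighted power of order $p$, work in the region where both solutions are bounded by $n$, and let $p$ grow exponentially with $n$. High powers of the positive part, combined with a change of variable, already occur in Kobylanski's proof for bounded solutions \cite{Ko}. The new point is a weight that gives the optimal growth rate of $p$, and this rate is the threshold above. As in \cite{HSX}, the argument applies to systems with jumps, including the borderline case in which the coefficient of the jump integrand is $-1$.

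The examples of non-uniqueness use the same weight, with its exponents moved to the other side of their critical values. It then becomes a Lyapunov function in the sense of Khasminskii \cite{Kh}. With its help we run two solutions forward in time from different initial values and make them meet before $T$. The construction applies to the stochastic Riccati equation (SRE) of Hu and Zhou \cite{HZ} for cone-constrained linear-quadratic control. Indeed, in the simplest model without short selling, the logarithm of its solution has the generator $z|z|/2$.

Section \ref{sec:comp} proves the comparison theorem and deduces uniqueness for systems with jumps. Section \ref{sec:non} constructs multiple solutions. Section \ref{sec:sharp} combines the two to obtain the thresholds, and Section \ref{sec:sre} treats the SRE.

\section{A comparison theorem for quadratic BSDEJs with unbounded solutions}\label{sec:comp}

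Fix $T>0$. We work on a complete probability space carrying a $d$-dimensional Brownian motion $W$ and an independent Poisson random measure $N$ on $\R_+\times\cE$, with their augmented natural filtration $(\mathcal F_t)$. The compensator of $N$ is $\nu(\mathrm{d}e)\dd t$ with $\nu(\cE)<\infty$, and $\nu=0$ is allowed. We write $\widetilde N$ for the compensated measure, $T_1<T_2<\cdots$ for the jump times, and $\E_t$ for the conditional expectation given $\mathcal F_t$. Put $\cM=\{1,\ldots,\ell\}$ and $x^\pm=\max\{\pm x,0\}$. The letter $c$ denotes a positive constant whose value may change. Inequalities between integrands are meant $\mathrm{d}\PP\otimes\mathrm{d}t$-a.e.

For an $\R^\ell$-valued c\`adl\`ag adapted process $Y$, put $Y^*=\max_{i}\sup_{t\leq T}|Y_{i,t}|$. We use the classes
\begin{align*}
\Sexp&=\big\{Y \;\big|\; \E[e^{kY^*}]<\infty\text{ for all }k>0\big\},\\
\cD^\lambda&=\big\{Y \;\big|\; \E[\exp(e^{\lambda Y^*})]<\infty\big\},\quad\lambda>0.
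\end{align*}
Each $\cD^\lambda$ is contained in $\Sexp$. For $\kappa_+,\kappa_-\geq0$, define
\[
\lambda_*(\kappa_+,\kappa_-)=\frac{4\kappa_+\kappa_-}{\kappa_++\kappa_-},\qquad\lambda_*(0,0)=0 .
\]
This function is continuous, and $\lambda_*(\kappa,\kappa)=2\kappa$.

We consider two systems, indexed by $i\in\cM$:
\begin{align}
Y_{i,t}&=\xi_i+\int_t^T g_{i,s}\dd s-\int_t^T Z_{i,s}^\top\dd W_s-\int_t^T\!\!\int_\cE\Phi_{i,s}(e)\widetilde N(\mathrm{d}s,\mathrm{d}e),\label{sys}\\
\ov Y_{i,t}&=\ov\xi_i+\int_t^T \ov g_{i,s}\dd s-\int_t^T \ov Z_{i,s}^\top\dd W_s-\int_t^T\!\!\int_\cE\ov\Phi_{i,s}(e)\widetilde N(\mathrm{d}s,\mathrm{d}e).\label{sysbar}
\end{align}
Here $g_i$ and $\ov g_i$ stand for the generators evaluated along the solutions. A solution is always understood to have $Y$ c\`adl\`ag and adapted, $g,Z,\Phi$ predictable, and
\[
\int_0^T\Big(|g_{i,s}|+|Z_{i,s}|^2+\int_\cE|\Phi_{i,s}|\dd\nu\Big)\dd s<\infty\quad\text{a.s.}
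\]
We write $\delta Y=Y-\ov Y$, and define $\delta Z$, $\delta\Phi$, $\delta g$ in the same way.

\subsection{Comparison in the doubly exponential class}

\begin{theorem}\label{th:comp}
Let \eqref{sys} and \eqref{sysbar} hold, and put
\[
\alpha_s=1+\sum_{j\in\cM}\Big(|\ov Y_{j,s-}|+\int_\cE|\ov\Phi_{j,s}|\dd\nu\Big).
\]
Suppose there are constants $K\geq1$, $\kappa_+>0$, $\kappa_->0$ and predictable $\R^d$-valued processes $\beta_i$ such that, for all $i\in\cM$,
\begin{enumerate}
\item\label{c1} $\xi_i\leq\ov\xi_i$;
\item\label{c2} $|\beta_i|\leq K(1+|\ov Z_i|)$, and on $\{\delta Y_{i,s-}>0\}$,
\begin{align*}
\delta g_{i,s}+\int_\cE\delta\Phi_{i,s}\dd\nu
&\leq\beta_{i,s}^\top\delta Z_{i,s}+K|\delta Z_{i,s}|^2\\
&\quad+K\sum_{j\in\cM}\Big((\delta Y_{j,s-})^++\int_\cE(\delta Y_{j,s-}+\delta\Phi_{j,s})^+\dd\nu\Big);
\end{align*}
\item\label{c3} $-\kappa_-|\ov Z_i|^2-K\alpha\leq\beta_i^\top\ov Z_i-\ov g_i\leq\kappa_+|\ov Z_i|^2+K\alpha$; and
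\item\label{c4} $Y,\ov Y\in\cD^\lambda$ for some $\lambda>\lambda_*(\kappa_+,\kappa_-)$.
\end{enumerate}
Then $Y_i\leq\ov Y_i$ for every $i\in\cM$.
\end{theorem}

The jump terms are handled by the next inequality, which takes the place of \cite[Lemma 2.1]{HSX}. It matters that its constant is linear in $p$.

\begin{lemma}\label{lem:ineq}
For $p\geq2$, $a\geq1$ and $x,y\in[0,\infty)^\ell$,
\[
\sum_{j}y_j^p-pa\sum_{i,j}x_i^{p-1}y_j\geq-p\,a^2\ell^2\sum_i x_i^p .
\]
\end{lemma}

\begin{proof}
Apply Young's inequality $pu^{p-1}v\leq(p-1)u^p+v^p$ with $u=(a\ell^{1/p})^{1/(p-1)}x_i$ and $v=\ell^{-1/p}y_j$. Since $u^p\leq a^2\ell x_i^p$, this gives $pax_i^{p-1}y_j\leq pa^2\ell x_i^p+y_j^p/\ell$. Now sum over $i$ and $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comp}]
Write $\lambda_*=\lambda_*(\kappa_+,\kappa_-)$ and $S=Y^*\vee\ov Y^*$. By condition \ref{c4},
\begin{align}\label{tailS}
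\PP(S>n)\leq c\exp(-e^{\lambda n}),\quad n\geq0.
\end{align}

\emph{Step 1: integrability.} Let $\mathcal I$ be the set of nonnegative random variables $X$ such that $\E\exp(kX^r)<\infty$ for all $k>0$ and $r\geq1$. It is closed under sums and positive multiples, and it contains $S$. We claim that $\int_0^T\alpha_s\dd s\in\mathcal I$. It suffices to check, when $v:=T\nu(\cE)>0$, that
\[
I_j:=\int_0^T\!\!\int_\cE|\ov Y_{j,s-}+\ov\Phi_{j,s}|\dd\nu\dd s
\]
belongs to $\mathcal I$. As in \cite{HSX}, we use that the integrand is the value of $\ov Y_j$ just after a jump. By Jensen's inequality and the compensation formula,
\begin{align*}
\E\exp(kI_j^r)&\leq\frac1v\,\E\int_0^T\!\!\int_\cE\exp\big(kv^r|\ov Y_{j,s-}+\ov\Phi_{j,s}|^r\big)\dd\nu\dd s\\
&=\frac1v\,\E\sum_{T_l\leq T}\exp\big(kv^r|\ov Y_{j,T_l}|^r\big)
\leq\frac1v\,\E\big[N([0,T]\times\cE)\exp(kv^rS^r)\big]<\infty .
\end{align*}

\emph{Step 2: the weight.} Choose $q>1$ and $\mu$ with $q\lambda_*<\mu<\lambda$. Set
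\[
\theta_\pm=2q\kappa_\pm,\qquad\theta=\theta_+\vee\theta_-,\qquad c_0=(q-1)\min\{\theta_+\kappa_+,\theta_-\kappa_-\}>0 .
\]
From now on $n$ is a large integer, the constants $c$ do not depend on $n$, and
\[
p=e^{\mu n}.
\]
Let $\varphi:\R\to[0,1]$ be a $C^2$ function such that
\[
\varphi(x)=n^{-2}\big(e^{\theta_-(x-n)}+e^{-\theta_+(x+n)}\big),\quad x\in[-n,n].
\]
The average of the two exponents, with weights proportional to $\theta_+$ and $\theta_-$, equals $-2n\theta_+\theta_-/(\theta_++\theta_-)=-q\lambda_*n$. Hence, on $[-n,n]$,
\begin{align}\label{phi1}
n^{-2}e^{-q\lambda_*n}\leq\varphi\leq2n^{-2},\qquad|\varphi'|\leq\theta\varphi .
\end{align}
Put $\Xi_i=\beta_i^\top\ov Z_i-\ov g_i-\int_\cE\ov\Phi_i\dd\nu$. It satisfies the bounds in condition \ref{c3} with $K+1$ in place of $K$. We use the lower bound for the first exponential in $\varphi$ and the upper bound for the second. This gives, for $|x|\leq n$,
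\begin{align}\label{phi2}
\tfrac12\varphi''(x)|\ov Z_i|^2+\varphi'(x)\Xi_i\geq c_0\varphi(x)|\ov Z_i|^2-(K+1)\theta\varphi(x)\alpha .
\end{align}

\emph{Step 3: a submartingale.} Fix $t\in[0,T]$, and define
\[
\tau=\inf\Big\{s\geq t\;\Big|\;\max_i\big(|Y_{i,s}|\vee|\ov Y_{i,s}|\big)>n\Big\}\wedge T,
\qquad G_i=e^{\varphi(\ov Y_i)}\delta Y_i,\qquad F=\sum_{i\in\cM}(G_i^+)^p .
\]
In the integrands below, $G_i$ and $F$ are evaluated at $s-$, and $\varphi,\varphi',\varphi''$ at $\ov Y_{i,s-}$. For $s\in(t,\tau]$ we have $|\ov Y_{i,s-}|\leq n$ and $|G_i|\leq6n$. It\^o's formula gives
\[
\mathrm{d}G_i=m_i\dd s+\zeta_i^\top\dd W+\int_\cE\big(\widehat G_i(e)-G_i\big)N(\mathrm{d}s,\mathrm{d}e),
\]
where
\begin{align*}
\widehat G_i(e)&=e^{\varphi(\ov Y_{i,s-}+\ov\Phi_{i}(e))}\big(\delta Y_{i,s-}+\delta\Phi_{i}(e)\big),\qquad
\zeta_i=e^{\varphi}\delta Z_i+G_i\varphi'\ov Z_i,\\
m_i&=-e^\varphi\Big(\delta g_i+\int_\cE\delta\Phi_i\dd\nu\Big)+e^\varphi\varphi'\ov Z_i^\top\delta Z_i\\
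&\quad+G_i\Big[\tfrac12\big(\varphi''+(\varphi')^2\big)|\ov Z_i|^2-\varphi'\Big(\ov g_i+\int_\cE\ov\Phi_i\dd\nu\Big)\Big].
\end{align*}
Put $\Sigma=\sum_j\big(G_j^++\int_\cE\widehat G_j^+\dd\nu\big)$. We apply condition \ref{c2}, substitute $e^\varphi\delta Z_i=\zeta_i-G_i\varphi'\ov Z_i$, and use that $1\leq e^{\varphi}\leq3$ on $\R$. On $\{G_i>0\}$ this yields
\begin{align}\label{drift}
m_i&\geq G_i\Big[\tfrac12\varphi''|\ov Z_i|^2+\varphi'\Xi_i-\big(\tfrac12+2KG_i\big)(\varphi')^2|\ov Z_i|^2\Big]\nn\\
&\quad-|\beta_i-\varphi'\ov Z_i|\,|\zeta_i|-2K|\zeta_i|^2-3K\Sigma .
\end{align}
Between jumps, the drift of $(G_i^+)^p$ is
\[
J_i:=p(G_i^+)^{p-2}\Big(G_im_i+\frac{p-1}{2}|\zeta_i|^2\Big).
\]
For large $n$ we have $\frac{p-1}2-12Kn\geq\frac p4$. Moreover,
\[
\frac p4|\zeta_i|^2-G_i|\beta_i-\varphi'\ov Z_i|\,|\zeta_i|\geq-\frac{G_i^2}{p}|\beta_i-\varphi'\ov Z_i|^2\geq-\frac cpG_i^2\big(1+|\ov Z_i|^2\big).
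\]
Combining these two facts with \eqref{phi1}--\eqref{drift}, we obtain on $(t,\tau]$
\begin{align*}
J_i&\geq p(G_i^+)^p\Big[\Big(c_0\varphi-\big(\tfrac12+12Kn\big)\theta^2\varphi^2-\frac cp\Big)|\ov Z_i|^2-(K+1)\theta\varphi\alpha-\frac cp\Big]-3Kp(G_i^+)^{p-1}\Sigma .
\end{align*}
By \eqref{phi1} and $\mu>q\lambda_*$, we have $n\varphi\to0$ and $p\varphi\to\infty$ uniformly on $[-n,n]$ as $n\to\infty$. So the coefficient of $|\ov Z_i|^2$ is nonnegative for large $n$. Since $\alpha\geq1$, it follows that
\[
J_i\geq-p\alpha(G_i^+)^p-3Kp(G_i^+)^{p-1}\Sigma .
\]
After compensating the jumps, the drift of $F$ on $(t,\tau]$ is therefore
\begin{align*}
\sum_iJ_i+\int_\cE\Big(\sum_j(\widehat G_j^+)^p-F\Big)\dd\nu
&\geq-\big(p\alpha+\nu(\cE)\big)F-3Kp\sum_{i,j}(G_i^+)^{p-1}G_j^+\\
&\quad+\int_\cE\Big(\sum_j(\widehat G_j^+)^p-3Kp\sum_{i,j}(G_i^+)^{p-1}\widehat G_j^+\Big)\dd\nu\\
&\geq-c_1p\alpha F,
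\end{align*}
with $c_1$ independent of $n$. In the last step we used $\sum_{i,j}(G_i^+)^{p-1}G_j^+\leq\ell F$ and Lemma \ref{lem:ineq}. Consequently $\exp\big(c_1p\int_t^s\alpha_u\dd u\big)F_s$ is a local submartingale on $[t,\tau]$.

\emph{Step 4: the limit $n\to\infty$.} Put $R=c_1\int_0^T\alpha_s\dd s+6S$. It does not depend on $n$, and it belongs to $\mathcal I$ by Step 1. The local submartingale is nonnegative and bounded by the integrable variable $\ell e^{pR}$, so it is a submartingale. On $\{S\leq n\}$ we have $\tau=T$, and $F_T=0$ by condition \ref{c1}. Hence
\[
\E\big[((\delta Y_{i,t})^+)^p\big]\leq\E[F_t]\leq\ell\,\E\big[e^{pR}\mathbf 1_{\{S>n\}}\big]\leq\ell\big(\E[e^{2pR}]\,\PP(S>n)\big)^{1/2}.
\]
Choose $r>1$ with $\mu/(r-1)<\lambda-\mu$. From $2pR\leq R^r+(2p)^{r/(r-1)}$, \eqref{tailS} and Jensen's inequality,
\[
\E\big[(\delta Y_{i,t})^+\big]\leq c^{1/p}\exp\Big((2e^{\mu n})^{1/(r-1)}-\tfrac12e^{(\lambda-\mu)n}\Big).
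\]
The right-hand side tends to $0$ as $n\to\infty$. Thus $\delta Y_{i,t}\leq0$ a.s.\ for each $t$, and right-continuity completes the proof.
\end{proof}

\begin{remark}
Condition \ref{c2} accommodates the jump conditions of \cite{HSX}. Suppose that the $i$-th jump integrand contributes at most $\int_\cE\rho\,\delta\Phi_i\dd\nu$ to $\delta g_i$, with $-1\leq\rho\leq c$. On $\{\delta Y_{i,s-}>0\}$ we then have $(1+\rho)\delta\Phi_i\leq(1+c)(\delta Y_{i,s-}+\delta\Phi_i)^+$, as required.
\end{remark}

\subsection{Uniqueness for diagonally quadratic systems}

We now let $g_{i,s}=f_i(s,Y_{s-},Z_{i,s},\Phi_s)$, where the generator $f_i(s,y,z,\phi)$ is defined for $(y,z,\phi)\in\R^\ell\times\R^d\times L^1(\nu;\R^\ell)$ and is predictable in $(\omega,s)$.

\begin{assumption}[Locally Lipschitz case]\label{A}
There are $L,\gamma>0$ such that, for all $i$ and all arguments, $|f_i(s,0,0,0)|\leq L$ and
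\begin{align*}
|f_i(s,y,z,\phi)-f_i(s,\ov y,\ov z,\ov\phi)|&\leq L\Big(|y-\ov y|+\int_\cE|\phi-\ov\phi|\dd\nu\Big)+\Big(L+\frac\gamma2\big(|z|+|\ov z|\big)\Big)|z-\ov z| .
\end{align*}
\end{assumption}

\begin{assumption}[Smooth case]\label{B}
Each $f_i$ is differentiable in $z$, and $\nabla_zf_i$ is Lipschitz in $z$, uniformly in the other arguments. There are $\kappa_+,\kappa_-\geq0$ such that, for every $\ep>0$ and some constant $c_\ep$,
\[
\pm\big(z^\top\nabla_zf_i-f_i\big)(s,y,z,\phi)\leq(\kappa_\pm+\ep)|z|^2+c_\ep\Big(1+|y|+\int_\cE|\phi|\dd\nu\Big).
\]
\end{assumption}

For uniqueness, the coupling need not be monotone.

\begin{theorem}\label{th:uniq}
Under Assumption \ref{A}, the BSDEJ \eqref{sys} has at most one solution with $Y\in\cD^\lambda$ whenever $\lambda>3\gamma$. Under Assumptions \ref{A} and \ref{B}, the same holds whenever $\lambda>\lambda_*(\kappa_+,\kappa_-)$.
\end{theorem}

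\begin{proof}
Let $(Y,Z,\Phi)$ and $(\ov Y,\ov Z,\ov\Phi)$ be two such solutions. For the first assertion, take
\[
\beta_i=\big(L+\gamma|\ov Z_i|\big)\frac{\delta Z_i}{|\delta Z_i|}\mathbf 1_{\{\delta Z_i\neq0\}}.
\]
Since $|Z_i|\leq|\ov Z_i|+|\delta Z_i|$, we have
\begin{align}\label{lin}
\delta g_i\leq\beta_i^\top\delta Z_i+c|\delta Z_i|^2+L\Big(|\delta Y_{s-}|+\int_\cE|\delta\Phi|\dd\nu\Big).
\end{align}
Also $|\beta_i^\top\ov Z_i-\ov g_i|\leq\frac32\gamma|\ov Z_i|^2+2L|\ov Z_i|+L\alpha$. So condition \ref{c3} holds with both $\kappa_+$ and $\kappa_-$ equal to $\frac32\gamma+\ep$, for any $\ep>0$ and a suitable $K$. For the second assertion, take $\beta_i=\nabla_zf_i(s,\ov Y_{s-},\ov Z_i,\ov\Phi)$. Then \eqref{lin} follows from Taylor's formula, and condition \ref{c3} holds with the constants $\kappa_\pm+\ep$. In both cases $|\beta_i|\leq L+\gamma|\ov Z_i|$, and condition \ref{c4} holds for small $\ep$.

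The same estimates hold with the two solutions exchanged. We apply Theorem \ref{th:comp} to the $2\ell$-dimensional processes $(Y,\ov Y)$ and $(\ov Y,Y)$. For this pair, the sum in condition \ref{c2} is
\[
\sum_{j\in\cM}\Big(|\delta Y_{j,s-}|+\int_\cE|\delta Y_{j,s-}+\delta\Phi_j|\dd\nu\Big).
\]
A multiple of it dominates $|\delta Y_{s-}|+\int_\cE|\delta\Phi|\dd\nu$, so \eqref{lin} implies condition \ref{c2}. We conclude that $Y=\ov Y$. Comparing jumps and quadratic variations gives $\Phi=\ov\Phi$ and $Z=\ov Z$.
\end{proof}

\section{Construction of multiple solutions}\label{sec:non}

From now on $\nu=0$ and $\ell=1$, so we deal with the BSDE \eqref{bsde} in the Brownian filtration. In this section the generator is a deterministic continuous function $f:\R^d\to\R$ of $z$ alone. The next assumption says, roughly, that $z^\top\nabla f(z)-f(z)$ takes both signs at the quadratic scale.

\begin{assumption}\label{C}
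There are constants $K\geq1$, $\kappa_+>0$, $\kappa_->0$ and two sequences $(z_k^\pm,b_k^\pm)\in(\R^d\setminus\{0\})\times\R$, $k\geq0$, such that $|z_k^\pm|\to\infty$ and
\begin{align}\label{signs}
b_k^+-\frac{f(z_k^+)}{|z_k^+|^2}\geq\kappa_+,\qquad b_k^--\frac{f(z_k^-)}{|z_k^-|^2}\leq-\kappa_- .
\end{align}
Each term $(z,b)$ of either sequence satisfies $|f(z)|\leq K|z|^2$, $K^{-1}\leq|b|\leq K$, and
\begin{align}\label{radial}
f((1+\eta)z)-f(z)\geq(b\eta-K\eta^2)|z|^2\quad\text{for all }|\eta|\leq K^{-1}.
\end{align}
\end{assumption}

\begin{theorem}\label{th:non}
Suppose Assumption \ref{C} holds and $0<\lambda<\lambda_*(\kappa_+,\kappa_-)$. Then there are a terminal value $\xi$ satisfying \eqref{double}, a number $x_0>0$, and solutions $(Y^x,Z^x)$, $x\in[0,x_0]$, of \eqref{bsde} with this terminal value, such that
\[
Y_0^x=Y_0^0+x,\qquad0\leq Y^x-Y^0\leq1,\qquad Y^x\in\cD^\lambda .
\]
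Moreover, $\int_0^T|Z_t^x|^2\dd t$ has a finite exponential moment of some positive order.
\end{theorem}

\begin{proof}
Write $\lambda_*=\lambda_*(\kappa_+,\kappa_-)$, and choose $q>1$ with $q^2\lambda<\lambda_*$. Set
\[
\theta_\pm=\frac{2\kappa_\pm}{q},\qquad\theta=\theta_+\vee\theta_-,\qquad
m=\frac q2\Big(\frac1{\theta_+}-\frac1{\theta_-}\Big),\qquad V(u)=e^{\theta_-u}+e^{-\theta_+u}.
\]
Let $s_0\geq1$ be a constant, to be enlarged below, such that
\begin{align}\label{s0}
|m|/s_0\leq\min\{1,\ \kappa_+-\theta_+/2,\ \kappa_--\theta_-/2\}.
\end{align}

\emph{Step 1: a forward process.} Put $t_k=T(1-2^{-k})$. Passing to subsequences, we may assume $|z_k^\pm|^2(t_{k+1}-t_k)\geq1$ for all $k$. Given a regime $\iota_t\in\{+,-\}$, let
\[
(Z_t,b_t)=(z_k^{\iota_t},b_k^{\iota_t})\quad\text{for }t\in(t_k,t_{k+1}],\qquad a_t=f(Z_t)/|Z_t|^2 .
\]
On $[0,T)$ define
\begin{align*}
s_t&=s_0+\int_0^t|Z_r|^2\dd r,& B_t&=\int_0^tZ_r^\top\dd W_r,\\
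Y_t&=m\log s_0-\int_0^tf(Z_r)\dd r+B_t,& U_t&=Y_t-m\log s_t .
\end{align*}
The regime is left-continuous and is specified recursively. It starts at $+$, changes to $-$ when $U$ reaches $1$, returns to $+$ when $U$ next reaches $-1$, and so on. Between two changes all the processes are explicit functionals of $W$. On each $[0,t_k]$ the coefficients are bounded, so $U$ cannot cross $[-1,1]$ infinitely often there. The processes are thus well defined and adapted on $[0,T)$. By construction, $s_t\uparrow\infty$ as $t\uparrow T$, and
\begin{align}\label{regime}
\iota_t=-\ \text{ on }\{U_t>1\},\qquad\iota_t=+\ \text{ on }\{U_t<-1\}.
\end{align}

We use $s$ as a clock, noting that $\mathrm{d}\langle B\rangle_t=\mathrm{d}s_t$. It is convenient to put $\mathrm{d}\widehat B_t=\mathrm{d}B_t-b_t\dd s_t$. Then
\[
\mathrm{d}U_t=v_t\dd s_t+\mathrm{d}\widehat B_t,\qquad v_t:=b_t-a_t-m/s_t,\qquad|v_t|\leq2K+1 .
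\]
By \eqref{signs}, \eqref{s0} and \eqref{regime}, we have $v\leq-\theta_-/2$ on $\{U>1\}$ and $v\geq\theta_+/2$ on $\{U<-1\}$. Therefore
\begin{align}\label{lyap}
\tfrac12V''(U)+vV'(U)=\theta_-\Big(\frac{\theta_-}2+v\Big)e^{\theta_-U}+\theta_+\Big(\frac{\theta_+}2-v\Big)e^{-\theta_+U}\leq c_2,
\end{align}
where $c_2>0$ does not depend on $s_0$.

\emph{Step 2: a barrier.} Define
\begin{align*}
M_t&=\frac14\exp\Big(-\int_0^tb_r\dd B_r+\frac12\int_0^tb_r^2\dd s_r\Big),\\
H_t&=1-s_t^{-q}V(U_t)-\frac{c_2}{q-1}s_t^{1-q}-M_t .
\end{align*}
Since $U_0=0$, we can fix $s_0$ so large that $H_0\geq\frac12$. We have $\mathrm{d}M=-bM\dd\widehat B$. It\^o's formula and \eqref{lyap} give
\begin{align}\label{dH}
\mathrm{d}H_t=\psi_t\dd s_t+h_t\dd\widehat B_t,\qquad\text{with }\ \psi_t\geq0\ \text{ and }\ h_t=b_tM_t-s_t^{-q}V'(U_t).
\end{align}
Let $\sigma=\inf\{t<T\mid H_t=0\}\wedge T$, and put $s_T=\infty$. Up to time $\sigma$,
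\begin{align}\label{before}
0\leq H\leq1,\qquad M\leq1,\qquad V(U)\leq s^q,\qquad|h|\leq K+\theta .
\end{align}

For $u>0$, let $\rho<T$ be the time at which $s$ reaches $s_0+u$. The process $M^{-1/2}$ is the product of $2\exp(-\frac18\int b^2\dd s)$ and the stochastic exponential of $\frac12\int b\dd B$. As $|b|\geq K^{-1}$, we get
\begin{align}\label{clock}
\PP(s_\sigma>s_0+u)\leq\PP(M_\rho\leq1)\leq\E\big[M_\rho^{-1/2}\big]\leq2e^{-u/(8K^2)} .
\end{align}
In particular, $\sigma<T$ and $H_\sigma=0$ a.s. The bound $V(U)\leq s^q$ implies
\[
-\frac q{\theta_+}\log s\leq U\leq\frac q{\theta_-}\log s .
\]
By the choice of $m$, it follows that
\begin{align}\label{Ybound}
\sup_{t\leq\sigma}|Y_t|\leq\frac q2\Big(\frac1{\theta_+}+\frac1{\theta_-}\Big)\log s_\sigma=\frac{q^2}{\lambda_*}\log s_\sigma .
\end{align}

\emph{Step 3: a second process that meets the first.} Put
\[
\ep=\frac1{4K(K+\theta)},\qquad x_0=\frac\ep4,\qquad\eta_t=2\ep H_th_t .
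\]
Then $4K\ep\leq1$, and $|\eta|\leq K^{-1}$ on $[0,\sigma]$ by \eqref{before}. For $x\in[0,x_0]$ and $t\leq\sigma$, define
\[
D_t^x=x-\int_0^t\big[f((1+\eta_r)Z_r)-f(Z_r)\big]\dd r+\int_0^t\eta_r\dd B_r .
\]
By \eqref{dH},
\[
\mathrm{d}(\ep H^2)=\big(2\ep H\psi+\ep h^2-b\eta\big)\dd s+\eta\dd B .
\]
The stochastic integrals in $\ep H^2$ and $D^x$ coincide. Using \eqref{radial}, we obtain on $[0,\sigma]$
\[
\mathrm{d}(\ep H^2-D^x)\geq\big(2\ep H\psi+\ep h^2-K\eta^2\big)\dd s\geq\ep h^2\big(1-4K\ep H^2\big)\dd s\geq0 .
\]
Since $D_0^x=x\leq\ep H_0^2$, we have $D^x\leq\ep H^2$ on $[0,\sigma]$. But $H_\sigma=0$. So the continuous process $D^x$ has a first zero $\sigma^x\leq\sigma$, and $0\leq D^x\leq\ep$ on $[0,\sigma^x]$.

\emph{Step 4: the solutions.} For $t\in[0,T]$, set
\[
Y_t^x=Y_{t\wedge\sigma}-f(0)(t-\sigma)^++D^x_{t\wedge\sigma^x},\qquad
Z_t^x=\big(1+\eta_t\mathbf 1_{\{t\leq\sigma^x\}}\big)Z_t\mathbf 1_{\{t\leq\sigma\}} .
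\]
Then $\mathrm{d}Y^x=-f(Z^x)\dd t+(Z^x)^\top\mathrm{d}W$ on $[0,T]$, and $Y_0^x=m\log s_0+x$. The terminal value
\[
\xi:=Y_T^x=Y_\sigma-f(0)(T-\sigma)
\]
does not depend on $x$. By \eqref{Ybound}, $\exp(\lambda(Y^x)^*)\leq c\,s_\sigma^{q^2\lambda/\lambda_*}$. The exponent $q^2\lambda/\lambda_*$ is less than one, so \eqref{clock} shows that $Y^x\in\cD^\lambda$. In particular, \eqref{double} holds. The last assertion follows from $\int_0^T|Z^x_t|^2\dd t\leq4s_\sigma$ and \eqref{clock}.
\end{proof}

\begin{remark}
For $x>0$, the difference $Y^x-Y^0$ is bounded, vanishes at $T$, and is positive at $0$. It is therefore not a local martingale under any equivalent measure. So the stochastic exponential obtained by linearizing $f$ between the two solutions is never a martingale.
\end{remark}

\begin{remark}
The following heuristic, which is not used in any proof, explains the double exponential. Let $\kappa_+=\kappa_-=\kappa$. Under the linearized dynamics, $Y$ can be given an inward drift $\kappa$ per unit of quadratic variation. It then stays in $[-n,n]$ for about $e^{2\kappa n}$ units. Following those dynamics for so long has probability about $\exp(-ce^{2\kappa n})$ under $\PP$. An event of this size can thus still affect $Y_0$.
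\end{remark}

\section{Sharp thresholds for scalar quadratic BSDEs}\label{sec:sharp}

We now express the preceding results in terms of the terminal value. We use the following existence result of Briand and Hu \cite{BH06,BH08}. If $f$ is predictable, continuous in $(y,z)$, and satisfies
\begin{align}\label{growth}
|f(t,y,z)|\leq c_3(1+|z|^2),
\end{align}
and if $|\xi|$ has exponential moments of all orders, then \eqref{bsde} has a solution with $Y\in\Sexp$.

\begin{lemma}\label{lem:apriori}
Suppose \eqref{double} and \eqref{growth} hold. Then every solution of \eqref{bsde} with $Y\in\Sexp$ satisfies $Y\in\cD^{\lambda'}$ for all $0<\lambda'<\lambda$.
\end{lemma}

\begin{proof}
Put $k=2c_3$. By It\^o's formula, the processes $e^{k(\pm Y_t+c_3t)}$ are local submartingales. They are submartingales because $Y\in\Sexp$. Hence, for $n\geq0$,
\[
e^{k|Y_t|}\leq e^{kc_3T}\Big(e^{kn}+\E_t\big[e^{k|\xi|}\mathbf 1_{\{|\xi|>n\}}\big]\Big).
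\]
Doob's maximal inequality, the Cauchy--Schwarz inequality and \eqref{double} give
\[
\PP\Big(Y^*>n+c_3T+\frac{\log2}{k}\Big)\leq e^{-kn}\,\E\big[e^{k|\xi|}\mathbf 1_{\{|\xi|>n\}}\big]\leq c\exp\big(-\tfrac12e^{\lambda n}\big).
\]
This tail bound implies the claim.
\end{proof}

\subsection{The class of locally Lipschitz generators}

\begin{theorem}\label{th:class}
Let $\gamma>0$.
\begin{enumerate}
\item Suppose $f$ satisfies Assumption \ref{A} and $f(\cdot,\cdot,0)$ is bounded. If \eqref{double} holds with some $\lambda>3\gamma$, then \eqref{bsde} has exactly one solution with $Y\in\Sexp$.
\item There is $f\in C^\infty(\R^d)$, satisfying \eqref{loclip} with $L=0$, such that for every $0<\lambda<3\gamma$ some $\xi$ satisfying \eqref{double} admits a continuum of solutions with $Y\in\cD^\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the first assertion $f$ satisfies \eqref{growth}, so a solution exists. It is unique by Lemma \ref{lem:apriori} and Theorem \ref{th:uniq}.

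For the second assertion we may take $d=1$, since $f$ can depend on one coordinate only. Choose $\chi\in C^\infty(\R;[-1,1])$ with $\chi=(-1)^k$ on $[k!+1,(k+1)!]$ for every $k\geq2$, and put
\[
f(z)=\gamma\int_0^zr\chi(r)\dd r .
\]
Then $|f'(z)|\leq\gamma|z|$, which gives \eqref{loclip} with $L=0$. Fix $\rho>1$, and set $z_k=\rho\,k!$ and $b_k=(-1)^k\gamma$. Splitting the integral at $(k-1)!$ and $k!$, we find
\[
f(z_k)=(-1)^k\frac\gamma2\big(\rho^2-2+o(1)\big)(k!)^2,\quad k\to\infty .
\]
Therefore
\[
b_k-\frac{f(z_k)}{z_k^2}=(-1)^k\gamma\Big(\frac12+\frac1{\rho^2}\Big)+o(1).
\]
For $|\eta|\leq(\rho-1)/(2\rho)$ and large $k$, the point $(1+\eta)z_k$ lies in $[k!+1,(k+1)!]$, and so
\[
f((1+\eta)z_k)-f(z_k)=b_k\Big(\eta+\frac{\eta^2}2\Big)z_k^2 .
\]
Given $0<\kappa<\frac32\gamma$, take $\rho$ close to $1$. The large even indices and the large odd indices then give two sequences satisfying Assumption \ref{C} with $\kappa_+=\kappa_-=\kappa$. Since $\lambda_*(\kappa,\kappa)=2\kappa$, Theorem \ref{th:non} applies to every $\lambda<3\gamma$.
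\end{proof}

\subsection{The threshold of a given generator}

\begin{theorem}\label{th:single}
Let $f:\R^d\to\R$ be differentiable with Lipschitz gradient. Put
\[
\kappa_\pm=\limsup_{|z|\to\infty}\frac{\big(z^\top\nabla f(z)-f(z)\big)^\pm}{|z|^2},\qquad\lambda_f=\lambda_*(\kappa_+,\kappa_-).
\]
\begin{enumerate}
\item If \eqref{double} holds with some $\lambda>\lambda_f$, then \eqref{bsde} has exactly one solution with $Y\in\Sexp$.
\item If $0<\lambda<\lambda_f$, then some $\xi$ satisfying \eqref{double} admits a continuum of solutions with $Y\in\cD^\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
The generator satisfies \eqref{growth} and Assumptions \ref{A} and \ref{B}. So a solution exists, and the first assertion follows from Lemma \ref{lem:apriori} and Theorem \ref{th:uniq}.

In the second assertion $\kappa_+$ and $\kappa_-$ are positive. By Theorem \ref{th:non} and the continuity of $\lambda_*$, it suffices to verify Assumption \ref{C} with the constants $\kappa_\pm-\ep$, for every small $\ep>0$. Put
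\[
b(z)=\frac{z^\top\nabla f(z)}{|z|^2},\qquad\kappa(z)=b(z)-\frac{f(z)}{|z|^2}.
\]
For $|z|\geq1$, both $b(z)$ and $f(z)/|z|^2$ are bounded. Taylor's formula gives \eqref{radial} with $b=b(z)$ and any sufficiently large $K$. It remains to find arbitrarily large points at which $\kappa(z)$ is nearly extremal and $b(z)$ stays away from zero.

Take $|z_k|\to\infty$ with $\kappa(z_k)\to\kappa_+$. By the Arzel\`a--Ascoli theorem, a subsequence of the functions $r\mapsto f(rz_k)/|z_k|^2$ converges in $C^1([\frac12,1])$ to some $w$. Along this subsequence,
\[
b(rz_k)\to\frac{w'(r)}r,\qquad\kappa(rz_k)\to\widehat\kappa(r):=\frac{rw'(r)-w(r)}{r^2}.
\]
The function $\widehat\kappa$ is continuous, $\widehat\kappa\leq\kappa_+$, and $\widehat\kappa(1)=\kappa_+$. If $w'$ vanished on an interval $[r_0,1]$ with $r_0<1$, we would have $\widehat\kappa(r_0)=\kappa_+/r_0^2>\kappa_+$, which is impossible. Hence there is $r$ with $w'(r)\neq0$ and $\widehat\kappa(r)>\kappa_+-\ep$. The pairs $(rz_k,b(rz_k))$, for large $k$, form the first sequence in Assumption \ref{C}. Applying the same selection to $-f$ gives the points of the second.
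\end{proof}

\begin{remark}
Here are three examples.
\begin{enumerate}
\item For $d=1$ and $f(z)=\frac\gamma2z|z|$, we have $\lambda_f=\gamma$.
\item Let $f(z)=\frac12z^\top Az$, where $A$ is symmetric with largest eigenvalue $a_+>0$ and smallest eigenvalue $-a_-<0$. Then $\lambda_f=2a_+a_-/(a_++a_-)$.
\item For $d=1$ and $f(z)=z^2(2+\sin(3\log|z|))$, we have $\kappa_\pm=\sqrt{10}\pm2$ and $\lambda_f=12/\sqrt{10}$. Since $f(z)\geq z^2$, the strictly quadratic condition of \cite{FHT20} does not by itself give uniqueness in $\Sexp$.
\end{enumerate}
\end{remark}

For homogeneous generators we can say exactly when exponential moments suffice.

\begin{theorem}\label{th:hom}
Let $f:\R^d\to\R$ have a Lipschitz gradient, and suppose $f(rz)=r^2f(z)$ for all $r\geq0$. Then \eqref{bsde} has at most one solution with $Y\in\Sexp$ for every $\xi$ if and only if $f\geq0$ on $\R^d$ or $f\leq0$ on $\R^d$.
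\end{theorem}

\begin{proof}
By Euler's identity, $z^\top\nabla f-f=f$. If $f$ changes sign, then $\lambda_f>0$, and uniqueness fails by Theorem \ref{th:single}.

For the converse we follow the argument of Briand and Hu \cite{BH08}. Replacing $Y$ by $-Y$ if necessary, we may assume $f\geq0$. Let $\Gamma>0$ be a Lipschitz constant of $\nabla f$. Taylor's formula and $f(z-\nabla f(z)/\Gamma)\geq0$ give $|\nabla f|^2\leq2\Gamma f$. So $\sqrt f$ is Lipschitz with constant $\sqrt{\Gamma/2}$. For $\vartheta\in(0,1)$, homogeneity gives $\sqrt{f(z)}\leq\vartheta\sqrt{f(\ov z)}+\sqrt{\Gamma/2}\,|z-\vartheta\ov z|$. By convexity of the square,
\[
f(z)-\vartheta f(\ov z)\leq\frac{\Gamma}{2(1-\vartheta)}|z-\vartheta\ov z|^2 .
\]
If $Y,\ov Y\in\Sexp$ are two solutions, then $\exp\big(\frac\Gamma{1-\vartheta}(Y-\vartheta\ov Y)\big)$ is therefore a submartingale. Hence
\[
Y_t-\vartheta\ov Y_t\leq\frac{1-\vartheta}\Gamma\log\E_t[e^{\Gamma\xi}].
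\]
Letting $\vartheta\uparrow1$ gives $Y\leq\ov Y$, and the reverse inequality follows by symmetry.
\end{proof}

\section{Application to a cone-constrained stochastic Riccati equation}\label{sec:sre}

Let $\Pi\subseteq\R^d$ be a closed convex cone. Let $r$ and $\mu$ be bounded predictable processes with values in $\R$ and $\R^d$, and let $G>0$ be $\mathcal F_T$-measurable. Consider the problem of minimizing $\E[GX_T^2]$ over $\Pi$-valued controls $u$, where
\[
\mathrm{d}X_t=(r_tX_t+u_t^\top\mu_t)\dd t+u_t^\top\dd W_t .
\]
The SRE associated with positive states is
\begin{align}\label{sre}
\begin{cases}
\mathrm{d}P_t=-\Big[2r_tP_t+\inf\limits_{v\in\Pi}\big(P_t|v|^2+2v^\top(P_t\mu_t+\Lambda_t)\big)\Big]\dd t+\Lambda_t^\top\dd W_t,\\
P_T=G,\qquad P_t>0\ \text{ for all }t\in[0,T].
\end{cases}
\end{align}
Hu and Zhou \cite{HZ} solved it when $G$ and $1/G$ are bounded. We call a solution \emph{moderate} if $\sup_tP_t$ and $\sup_tP_t^{-1}$ have moments of all orders.

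\begin{theorem}\label{th:sre}
Consider the condition
\begin{align}\label{Gcond}
\E\big[\exp\big(G^\lambda+G^{-\lambda}\big)\big]<\infty .
\end{align}
\begin{enumerate}
\item If \eqref{Gcond} holds with some $\lambda>1$, then \eqref{sre} has exactly one moderate solution.
\item Suppose $r=0$, $\mu=0$, and $\Pi$ is neither $\{0\}$ nor $\R^d$. Then for every $0<\lambda<1$ there is $G$ satisfying \eqref{Gcond} for which \eqref{sre} has a continuum of moderate solutions.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\pi$ be the projection onto $\Pi$. It is Lipschitz and positively homogeneous, and
\[
\inf_{v\in\Pi}\big(|v|^2-2v^\top y\big)=-|\pi(y)|^2,\qquad y^\top\pi(y)=|\pi(y)|^2,\qquad\nabla|\pi(y)|^2=2\pi(y).
\]
By It\^o's formula, $(P,\Lambda)$ solves \eqref{sre} if and only if $(Y,Z)=(\log P,\Lambda/P)$ solves \eqref{bsde} with
\[
\xi=\log G,\qquad f(t,z)=2r_t+\tfrac12|z|^2-|\pi(-\mu_t-z)|^2 .
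\]
Moderate solutions correspond to $Y\in\Sexp$. Also, \eqref{Gcond} is equivalent to \eqref{double}, because $e^{\lambda|\xi|}\leq G^\lambda+G^{-\lambda}\leq e^{\lambda|\xi|}+1$.

With $y=-\mu_t-z$, we compute
\[
z^\top\nabla_zf-f=\tfrac12|z|^2-|\pi(y)|^2-2\mu_t^\top\pi(y)-2r_t .
\]
Since $|\pi(y)|\leq|z|+|\mu_t|$, its absolute value is at most $\frac12|z|^2+c(1+|z|)$. Thus $f$ satisfies \eqref{growth} and Assumptions \ref{A} and \ref{B} with $\kappa_+=\kappa_-=\frac12$. As $\lambda_*(\frac12,\frac12)=1$, the first assertion follows from the existence result of Briand and Hu, Lemma \ref{lem:apriori} and Theorem \ref{th:uniq}.

In the second assertion, $f(z)=\frac12|z|^2-|\pi(-z)|^2$ is homogeneous of degree two, and $|f(z)|\leq\frac12|z|^2$. It equals $-\frac12|z|^2$ when $-z\in\Pi$, and $\frac12|z|^2$ when $-z$ belongs to the polar cone of $\Pi$. Both cones contain nonzero vectors. Hence $\lambda_f=1$, and Theorem \ref{th:single} applies.
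\end{proof}

\begin{remark}
The second assertion covers the no-shorting constraint, where $d=1$, $\Pi=[0,\infty)$ and $f(z)=\frac12z|z|$. It also covers an unconstrained incomplete market, where $d=2$, $\Pi=\R\times\{0\}$ and $f(z)=\frac12(z_2^2-z_1^2)$.
\end{remark}

\end{document}
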